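\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\DD}{\mathsf D}

\title[Blow-up for the forced defocusing Schr\"odinger equation]{Blow-up for the defocusing Schr\"odinger equation with a smooth force at every supercritical odd power in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Through the Madelung transform, the defocusing nonlinear Schr\"odinger equation describes a barotropic fluid with quantum pressure. We prove that for every odd power $p\ge7$ and every dimension $d\ge3$ the scalar equation with a suitable smooth compactly supported force has a smooth solution whose density becomes infinite in finite time. In three dimensions these are all the energy-supercritical odd powers, so global regularity for smooth data and forces holds there exactly when $p\le5$. The singularity is produced by a network of wave packets that rebuilds itself at ever smaller scales. The force can be taken arbitrarily small, but we do not remove it.
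\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Madelung \cite{Ma} observed that the Schr\"odinger equation becomes a system of fluid equations when the wave function is written in polar form. Khesin, Misio\l ek and Modin \cite{KMM} showed that this change of variables is a K\"ahler map, and extended it to several components. For the defocusing equation
\begin{equation}\label{nls}
\ii\dot\psi+\tfrac12\Delta\psi=|\psi|^{p-1}\psi+f,\qquad x\in\RR^d,
\end{equation}
with $f=0$, the fluid has density $|\psi|^2$ and adiabatic exponent $(p+1)/2$. The basic question about this fluid is whether its density can become infinite.

In three dimensions it cannot if $p\le5$ \cite{GV,CKSTT1}, and this remains true with any force $f\in C_c^\infty$, see \cite{Tao2}. Bourgain \cite{Bo} conjectured global regularity also in the energy-supercritical range $p>1+4/(d-2)$, whose model case is $d=3$, $p=7$. In this paper we settle the three-dimensional problem for all odd powers in the formulation of \cite{Tao2}, where a smooth force is allowed.

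\medskip
\noindent{\bf Main Theorem.} {\it Let $d\ge3$ and let $p\ge7$ be odd. For any $s\in\mathbb N$ and $\eta>0$ there exist $t_0<0$, a force $f\in C_c^\infty(\RR\times\RR^d)$ with $\|f\|_{C^s([t_0,0]\times\RR^d)}<\eta$, and a solution $\psi\in C^\infty([t_0,0)\times\RR^d)$ of \eqref{nls}, supported in $|x|<\eta$, such that
$$\|\psi(t)\|_{L^\infty}\ge|t|^{-\frac1{p-1}+\eta}\qquad\text{for $t$ close to }0.$$}

Since the support is small, the same holds on any flat torus. Multiplying $\psi$ by a cutoff in time gives blow-up from zero initial data, with a force that is still in $C_c^\infty$. Smooth compactly supported solutions are unique in $C_tH^\infty_x$, so we obtain the following dichotomy.

\begin{corollary}
Let $d=3$ and let $p\ge3$ be odd. Equation \eqref{nls} has a global smooth solution for all data and forces in $C_c^\infty$ if and only if $p\le5$.
\end{corollary}

Two kinds of blow-up results were known. Tao \cite{Tao2} treated the whole supercritical range, also with a smooth force, but for a vector-valued system whose nonlinearity is designed to fit the solution. For the scalar equation without a force, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} used implosions of the Madelung fluid to obtain blow-up for $(d,p)=(5,9),(6,5),(8,3),(9,3)$; see \cite{CGSS} for non-radial solutions. Self-similar blow-up was found recently by Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} for $(d,p)=(3,27),(4,9),(5,7)$, and in \cite{OA} for $d=12$ and large $p$. These scalar results rest on radial self-similar profiles, and to our knowledge the literature contains no such profile for low supercritical powers in three dimensions. Our theorem needs no profile. On the other hand, it does not decide the unforced problem, and it does not cover $p=3,5$ in higher dimensions.

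\smallskip

The mechanism is as follows. Take a wave packet of unit size, speed and density, and cut it into about $N^{d+1}$ pieces. Accelerate each piece to speed $N$, keeping a fixed fraction of its energy and hence a fraction $N^{-2}$ of its mass. Stack the pieces into one packet of size $1/N$. Its density is of order $N^{d-2}$, whereas a rescaled copy of the original packet needs only $N^{4/(p-1)}$. There is a surplus precisely in the supercritical range, and for large $N$ it pays for any constant loss.

We carry out these operations inside thin dense sheets of fluid. Outside the sheets the packets are so dilute that they move freely. Inside a sheet the density is arranged in layers, each of which brings exactly one four-wave interaction into resonance. New packets grow there from seeds smaller than any power of the scale, and a smooth force can supply such seeds. The sheets are themselves packets, emitted many generations earlier and focused on the way.

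Several ideas are borrowed. Frequency doubling along rectangles comes from Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2}. Blow-up by a self-replicating machine was proposed by Tao \cite{Tao1}. Letting a force plant small perturbations which the flow then amplifies, scale after scale, is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The expansions are those of multiphase geometric optics \cite{JMR,CDS}, and phase matching is classical in nonlinear optics \cite{ABDP}.

\section{Resonances as collisions}

Throughout, $p=2m+1$ with $m\ge3$. We write $x=(x_1,x')$ and $v(k)=k\cdot e_1$. Put $K(k)=(1,k,|k|^2)$. An integer combination of the phases $k_j\cdot x-|k_j|^2t/2$, with coefficients $n_j$ of sum one, is again such a phase exactly when $\sum n_jK(k_j)$ lies on the paraboloid $K(\RR^d)$.

\subsection{Generic schemes}

\begin{definition}
A \emph{collision} takes two distinct velocities $k_1,k_2$, the \emph{parents}, to the \emph{signal} $k_3=c+R\omega$ and the \emph{idler} $k_4=c-R\omega$. Here $c=(k_1+k_2)/2$, $R=|k_1-k_2|/2$ and $|\omega|=1$. It is \emph{level} if $\omega\perp e_1$.

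A \emph{scheme} consists of two velocities $k_\pm$, the \emph{pumps}, and a finite sequence of collisions whose parents are pumps or earlier signals. Some collisions are required to be level, and their signals are not used as parents. The scheme is \emph{positive} if $v>0$ on all its velocities.
\end{definition}

Schemes of a given combinatorial type form a manifold. Each collision $q$ gives the relation $K(k_1)+K(k_2)=K(k_3)+K(k_4)$. With $v_j=v(k_j)$, put
$$c_q=\frac1{v_1}+\frac1{v_2}-\frac1{v_3}-\frac1{v_4}.$$
We call a positive scheme \emph{generic} if
\begin{itemize}
\item[(G1)] the parts $k'$ of the pumps and signals are linearly independent over $\mathbb Q$;
\item[(G2)] the group generated by $K(0)$ and the $K(k_j)$ of the scheme contains no other point of the paraboloid;
\item[(G3)] $c_q\ne0$ for all $q$.
\end{itemize}
By (G1) the velocities are distinct, and every integer relation among $K(0)$ and the $K(k_j)$ is a unique integer combination of the collision relations.

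\begin{lemma}\label{generic}
Almost every positive scheme is generic.
\end{lemma}

\begin{proof}
For the three velocities $0,k_\pm$, a combination lies on the paraboloid only if $\sum_{i<j}n_in_j|k_i-k_j|^2=0$. Thus (G1) and (G2) hold for almost all pumps. Add one collision, and fix the component $v(k)$ of its signal $k$. Then $k'$ ranges over a sphere of dimension $d-2\ge1$ centred at $c'$, and (G1) persists off a countable set.

A new candidate for (G2) has the form $nK(k)+Y$, with $n\ne0$ and $Y=(1-n,z,e)$ in the old group. The equation $|nk+z|^2=n|k|^2+e$ is affine on this sphere, with linear part $2n(z'-(1-n)c')$. It therefore defines a null set unless $z'=(1-n)c'$. In that case (G1) for the old scheme gives $Y=\frac{1-n}2(K(k_1)+K(k_2))$. The equation then reduces to $n^2R^2=R^2$, and the candidate is the signal or the idler.

Finally, $c_q=0$ means $|v_1-v_2|=|v_3-v_4|$. This is a null condition on $\omega$, or on the parents if the collision is level.
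\end{proof}

Consider the map sending a scheme to its pumps and to some specified signals, called \emph{targets}. Sard's theorem and the coarea formula, applied to each of the countably many types, give the following.

\begin{corollary}\label{sard}
For almost all values of the pumps and targets, every positive scheme with these values is a regular point of this map and is a limit of generic schemes with the same values.
\end{corollary}

\subsection{Example: trees}

Suppose that each velocity carries a flux. A collision may take from each parent any amount $J$ smaller than both of their fluxes, and give $J$ to each product. A \emph{tree} is a scheme in which every signal but the last is a parent exactly once. The last signal is its target.

\begin{lemma}\label{tree}
Let the closed ball with diameter $[k_-,k_+]$ have centre $c$ and radius $R$ and lie in $\{v>0\}$. Let $v(w)>0$ and $\beta=|w-c|/R>1$. There is a positive tree with target $w$ such that:
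\begin{itemize}
\item[(i)] the last collision is level, and its four $v_j$ differ by factors less than $2$;
\item[(ii)] if the pumps have flux $F$, both parents of the last collision can be given the flux $F'=F/(32\beta^2)$;
\item[(iii)] an arbitrarily small perturbation fixing $k_\pm,w$ moves all other velocities off any given finite union of lines.
\end{itemize}
\end{lemma}

\begin{proof}
Take for the last collision a level one of very small radius. Its parents lie outside the ball, at distance less than $\sqrt2\beta R$ from $c$.

Let $k$ be outside the ball, with $v(k)>0$, and let $\tilde k$ be inside. Then $k,\tilde k$ are the products of the parents
$$\tfrac12(k+\tilde k)\pm\tfrac12|k-\tilde k|\,e,\qquad |e|=1,\quad e\perp k+\tilde k-2c.$$
Both parents have squared distance $\frac12(|k-c|^2+|\tilde k-c|^2)$ from $c$. Since $d\ge3$, we may take $e\perp e_1$, and then both have $v>0$. Repeat this step with $\tilde k$ near $c$ until the squared distance lies in $(R^2,2R^2)$. One more step, with a suitable $|\tilde k-c|\in(0,R)$, puts the parents on the boundary sphere. There they are signals of collisions of the pumps.

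Each parent of the last collision thus descends from $2^n\le4\beta^2$ such signals through $n$ levels. Give each of these signals the flux $F/2^{n+2}$, and transfer the fraction $1-1/(2n)$ at each level. At least $F/(32\beta^2)$ remains.

For (iii), work downwards from $w$. Each idler $\tilde k$ can move on a sphere, or in a hyperplane for the last collision, and $e$ can move on a circle. The parents and their antipodes with respect to $c$ then move on circles.
\end{proof}

\section{Collisions as amplifiers}

Consider finitely many complex amplitudes $b_j(\tau)$, with fluxes $F_j=v_j|b_j|^2$, four of which take part in a collision $q$. Put $P=\sum|b_j|^2$. The equations inside one layer of a sheet will be
\begin{equation}\label{model}
\ii v_jb_j'=\big(u(\tau)+2\gamma P-\gamma|b_j|^2\big)b_j+2\gamma M_j,
\end{equation}
where $(M_1,\dots,M_4)=(\bar b_2b_3b_4,\ \bar b_1b_3b_4,\ b_1b_2\bar b_4,\ b_1b_2\bar b_3)$ and $M_j=0$ otherwise. Here $\gamma>0$ is a constant and the real function $u$ is at our disposal. The total flux is conserved, so solutions are global. If $b_3=b_4=0$, only the phases change.

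\begin{lemma}\label{amp}
Let $c_q\ne0$. Fix incoming fluxes with $F_4=0$, and let $0<J<\min(F_1,F_2)$.
\begin{itemize}
\item[(i)] If $F_3>0$, there is a smooth $u$ on a finite interval for which the flux $J$ is transferred.
\item[(ii)] If $F_3=0$, there are $g>0$, a function $u=u_0+O(\ee^{2g\tau})$ on $\tau\le0$, and a smooth family of solutions $b(\tau;\zeta)$, $\zeta\in\mathbb C$, with the following properties. For $\zeta=0$ one has $b_3=b_4=0$. The difference $b(\tau;\zeta)-b(\tau;0)$ and its derivatives are $O(\ee^{g\tau})$ for bounded $\zeta$. For $\zeta=1$ the flux $J$ has been transferred at $\tau=0$.
\item[(iii)] Let $F_3=0$ and $F_1=F_2=F'$, and let $v_1,\dots,v_4$ differ by factors at most $2$. For $u\equiv u_0$ there is a family with the first two properties in (ii) for which $\zeta\mapsto b_3(0;\zeta)$ commutes with rotations and has a smooth inverse on the disc $v_3|b_3|^2\le c_*F'$. The constant $c_*\in(0,1)$ is absolute.
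\end{itemize}
\end{lemma}

\begin{proof}
Apply the Madelung transform to each component, $b_j=\sqrt{F_j/v_j}\,\ee^{\ii\theta_j}$, and put $\Theta=\theta_1+\theta_2-\theta_3-\theta_4$. Then
$$F_3'=F_4'=-F_1'=-F_2'=4\gamma\sqrt{\frac{F_1F_2F_3F_4}{v_1v_2v_3v_4}}\,\sin\Theta,$$
and the other fluxes are constant. At $\Theta=\pi/2$ one has
$$\Theta'=-c_q(u+2\gamma P)+\gamma\Big(\frac{F_1}{v_1^2}+\frac{F_2}{v_2^2}-\frac{F_3}{v_3^2}-\frac{F_4}{v_4^2}\Big).$$
Solve the flux equations with $\Theta=\pi/2$, and define $u$ by $\Theta'=0$. If $F_3>0$, then $\sqrt{F_4}$ leaves zero at a nonzero rate, which proves (i). If $F_3=0$, the transferred flux behaves like $\ee^{2g\tau}$ at $-\infty$, where $g=2\gamma|b_1b_2|/\sqrt{v_3v_4}$ is evaluated on the incoming state.

In the latter case multiply each $b_j$ by $\ee^{\ii\varpi_j\tau}$, where $v_j\varpi_j$ is the incoming value of $u_0+2\gamma P-\gamma|b_j|^2$. The choice of $u_0$ gives $\varpi_1+\varpi_2=\varpi_3+\varpi_4$. For $u\equiv u_0$ the system stays autonomous and the incoming state becomes an equilibrium. Its linearization $\mathsf A$ has a nilpotent block for the old amplitudes. The block for $(b_3,b_4)$ has eigenvalues $\pm g$, and its unstable space is parametrized by $b_3$.

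Picard iteration from $\tau=-\infty$ gives, for each vector $z$ of the unstable space, a unique solution equal to the equilibrium plus $\ee^{g\tau}z+O(\ee^{2g\tau})$. This solution is smooth in $z$, and the perturbation $u-u_0$ does not affect the argument. The solution with $\Theta=\pi/2$ belongs to the family, which proves (ii). In (iii), rescaling leaves an autonomous system for four amplitudes that depends only on the ratios of the $v_j$. The claim follows from the inverse function theorem and compactness.
\end{proof}

\section{A dense sheet as a collision chamber}

\subsection{Streams}

Let $\sigma\to0$ be a small parameter and let $A$ be a large constant depending only on $m$. We work with
\begin{equation}\label{semi}
\ii\dot\psi+\tfrac\eps2\Delta\psi=|\psi|^{2m}\psi,\qquad \eps=\sigma^A,
\end{equation}
and with the scales
$$\rho=\sigma^{25/m},\quad\Lambda=\sigma^{-30},\quad H=\sigma^{30m-55},\quad D=\sigma^{-24},\quad L=\log^2\sigma .$$
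Packets will have unit size and density $\rho$, and will travel distances $D$. Sheets will have density $\Lambda\rho$ and thickness $HL$. Note that
\begin{equation}\label{scales}
\rho^mD=\sigma,\qquad\rho^m\Lambda^{m-1}H=1,\qquad H\le\sigma^{35}.
\end{equation}
In this section, exponents denoted by $C$ are independent of $A$.

A family of functions is \emph{negligible} if all its derivatives are $O(\sigma^\infty)$. A \emph{formal solution} satisfies \eqref{semi} up to a negligible error. Our iterations gain a fixed power of $\sigma$ at each step. They yield formal solutions when stopped after a number of steps that tends to infinity slowly enough as $\sigma\to0$.

We use the following solutions of $\dot\varphi+\frac12|\nabla\varphi|^2=0$:
\begin{equation}\label{phase}
\varphi=c\cdot x-\tfrac12(|c|^2+R^2)t\pm R\,S(x-ct)+\mathrm{const}.
\end{equation}
For a \emph{plane} phase, $S=\omega\cdot x$. For a \emph{cylindrical} phase, $\omega\perp e_1$ and $S=-r$, where $r$ is the distance to a \emph{focal} subspace of codimension two orthogonal to $e_1$ and $\omega$. The upper sign gives a converging wave. The rays are the integral lines of $\DD=\pd_t+\nabla\varphi\cdot\nabla$. They are labelled by $x-t\nabla\varphi$ in the plane case, and by $(r\pm Rt,\vartheta,z)$ in the cylindrical case, where $(r,\vartheta,z)$ are cylindrical coordinates.

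Assign to each label a \emph{cost} between $1$ and $\sigma^{-C}$, and to $\DD$ the cost $1$. A function has \emph{order} $\nu$ if, for every $\eta>0$, each of its derivatives is $O(\sigma^{\nu-\eta})$ times the product of the corresponding costs.

\begin{lemma}\label{flight}
Consider a time interval of length at most $\sigma^{-C}$, with $R=O(1)$ and $1\le r\le\sigma^{-C}$ in the cylindrical case. Let $a$ and a real $\chi$ of order $-C$ be given at one time. They extend to a formal solution $a\,\ee^{\ii\chi+\ii\varphi/\eps}$, unique up to negligible terms and carried by the rays through the support of the data. The amplitude $a$ differs by order $A-C$ from the solution $a^0$ of $\DD a^0+\frac12(\Delta\varphi)a^0=0$ with the same data.
\end{lemma}

\begin{proof}
Equation \eqref{semi} follows from
\begin{equation}\label{wkb}
\DD\chi=-|a|^{2m},\qquad\DD a+\tfrac12(\Delta\varphi)a=\tfrac{\ii\eps}2\ee^{-\ii\chi}\Delta(a\ee^{\ii\chi}).
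\end{equation}
Solve these by successive substitution and integration along rays. Each round gains $\sigma^{A-C}$. The same estimate for a difference gives uniqueness.
\end{proof}

We call such a solution a \emph{stream}. Two kinds are needed.

A \emph{beam} is a stream $\sqrt\rho\,b\,\ee^{\ii\varphi/\eps}$ with a plane phase, where $b$ has bounded support and order $0$, and each label costs $\sigma^2/H$. By \eqref{scales}, during a time $O(D)$ the amplitude $b$ changes along rays only by order $1$.

A \emph{sheet} with profile $\mathfrak a$ is a converging cylindrical stream with $c=0$ and $R=O(\sigma^{32})$, whose focal subspace lies in $\{x_1=0\}$ at distance $1/\sigma$ from the origin, and for which
$$a^0(0,x)=\mathfrak a(\xi)h(x'),\qquad\xi=x_1/H.$$
Here $h$ is a fixed cutoff, equal to $1$ on a large ball. The profile is supported in an interval $I=[0,O(L)]$ and satisfies $|\mathfrak a^{(i)}|\lesssim\sqrt{\Lambda\rho}\,\sigma^{-i}$. The label $\vartheta$ costs $1/(\sigma^2H)$ and the others cost $1$. During a bounded time a sheet is compressed by a factor $1+O(R/r)=1+O(\sigma^{33})$.

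\subsection{Crossing a sheet}

Write $y=(t,x')$. A \emph{core} is a set $\{\operatorname{dist}(\xi,I)\le\mathrm{const}\}$. A family on a bounded region of space-time belongs to $\cS^\nu$ if, for some core and all $\alpha,i$ and $\eta>0$,
$$|\pd_y^\alpha\pd_\xi^ia|\lesssim\sigma^{\nu-\eta}(\sigma^2/H)^{|\alpha|}\cdot\begin{cases}\Lambda^i&\text{in the core,}\\1&\text{outside it.}\end{cases}$$
Let $\cS^\nu_c$ consist of the families in $\cS^\nu$ supported in a core. A beam is \emph{flat with flux $F$} on a box in $y$-space if its amplitude on $\{x_1=0\}$ is $b^0+\cS^1$, where $b^0\in\cS^0$ is constant on the box and $v|b^0|^2=F$ there.

Fix a generic scheme which is a regular point as in Corollary \ref{sard} and is a union of trees from Lemma \ref{tree} with common pumps. Fix $F>0$. For each tree fix boxes $B\Subset B^+$, with the $B^+$ pairwise disjoint, and assign to its target $w$ one of two tasks:
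\begin{itemize}
\item[(a)] \emph{emission} of an amplitude $b^*\in C_c^\infty(\operatorname{int}B)$ with $v(w)|b^*|^2\le c_*F'$;
\item[(b)] \emph{amplification} of a flux $F_w>0$ by $J\in(0,F')$; in this case there is only one tree.
\end{itemize}

\begin{proposition}\label{site}
Let the pumps and targets be perturbed by $O(\sigma)$. There is a profile $\mathfrak a$ with the following property. Take as incoming streams a sufficiently wide sheet with this profile and two pump beams that are flat with flux $F$ on each $B^+$. In case (b) add a beam of velocity $w$, flat with flux $F_w$ on $B^+$. In case (a) prescribe an outgoing beam of velocity $w$ with amplitude $b^*+\cS^1$ on $\{x_1=0\}$.

Then, for large fixed $T$, there is a formal solution on $|t|\le T$ which equals the sum of the incoming streams near $t=-T$. Near $t=T$ it is a sum of streams with disjoint supports: one on the rays of the sheet, and one beam for each velocity of the scheme, up to $O(\sigma)$. In case (a) the beam of velocity $w$ is the prescribed one. In case (b) it is flat with flux $F_w+J$ on $B$.

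If $b^*=0$, one may prescribe a \emph{convoy} instead of a beam. This is a finite set of converging cylindrical streams, with common parameters $c,R,\omega$ determined by the perturbed data and satisfying $c+R\omega=w$. Their amplitudes must lie in $\sqrt\rho\,\cS^1$ and cross $\{x_1=0\}$ in a fixed compact subset of $\operatorname{int}B$. Their supports must be $\sigma^9$ apart in the variable $x_1-v(c)t$, and on them $r\ge\sigma^{-20}$ and $|\nabla\varphi-w|\le\sigma^{35}$. The last idler is then a set of diverging cylindrical streams.
\end{proposition}

\begin{proof}
\emph{Step 1: the model solution.} By (G3) we can choose distinct numbers $V_q\in[1,2]$ with the following property: whenever $V$ is $0$ or one of the $V_q$, the nonzero numbers among the $c_q(V_q-V)$ are independent over $\mathbb Q$. Put
$$\gamma(V)=\tfrac12m^2(m+1)^{1/m}V^{1-1/m}.$$
For the successive collisions of each tree choose strictly decreasing boxes $B_q$ between $B^+$ and $B$. Let $\zeta_q(y)$ be a cutoff supported inside $B_q$ and equal to $1$ near the next box, or near $B$ for the last collision.

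For each $y$, start from the incoming amplitudes $b^0(y)$ and solve \eqref{model}, with $\gamma=\gamma(V_q)$, on consecutive $\tau$-intervals, one for each collision. We call them \emph{layers}. For a collision that is not the last of its tree, use Lemma \ref{amp}(ii) on a layer of length $L$, with $\zeta=\zeta_q(y)$ and with $J$ as in Lemma \ref{tree}. Cut off $b(\tau;\zeta)-b(\tau;0)$ at distance $L/2$ from the end of the layer; the error $O(\ee^{-gL/2})$ is negligible. The lemma applies because the state entering the layer is constant on $B_q$. Off the support of $\zeta_q$ only the phases change.

For the last collision use Lemma \ref{amp}(i) in case (b). In case (a) use (iii), again on a layer of length $L$, and choose $\zeta(y)$ so that the final amplitude is $b^*(y)$. This is possible because later layers only multiply that amplitude by a phase depending on $|\zeta|^2$. Call the result $b^0(y,\tau)$.

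\smallskip
\emph{Step 2: the profile.} Let $\tau=\tau(\xi)$ be a smooth nondecreasing function with $\tau'=1$ on $I$, except on \emph{joints} of length $O(\sigma)$ at the ends of the layers. It is constant near the junctions and outside $I$. Then, up to a negligible error,
$$\pd_\xi b^0=X^0(\xi,b^0),\qquad b^0\in\cS^0,$$
where $X^0$ is $\tau'$ times the vector field \eqref{model}. From now on $u(\xi)$ denotes $\tau'(\xi)u(\tau(\xi))$.

Choose $V(\xi)$ equal to $V_q$ on layer $q$ and to $0$ outside $I$. It varies only where $\tau'=0$, and $V^{1/2m}$ is smooth on the scale $\sigma$. Define the profile by
$$(m+1)\,\mathfrak a^{2m}=(\Lambda V+u)/H.$$

Replace the momentum relation of each collision by
$$k_1+k_2-k_3-k_4=(\eps\Lambda/H)\,c_qV_q\,e_1,$$
keeping the energy relation and the level conditions. Since the scheme is a regular point, the implicit function theorem gives a solution with the perturbed pumps and targets, within $O(\sigma)$ of the scheme. Here and in the phases below, $v_j$ and $c_q$ refer to this solution. Let $\varphi_j$ be its plane phases. For each member of a convoy and its idler use instead the two cylindrical phases \eqref{phase}, which have the same sum as the plane ones. The members are treated separately, since their rays and those of their idlers stay apart.

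Give the sheet the index $0$, and put
$$\Phi_0=\frac{\varphi_0}\eps+\chi,\qquad\Phi_j=\frac{\varphi_j}\eps-\frac\Lambda{v_j}\int_{-\infty}^\xi V\quad(j\ne0).$$
For each collision, $\Theta_q=\Phi_1+\Phi_2-\Phi_3-\Phi_4$ depends only on $\xi$, and
\begin{equation}\label{theta}
\Theta_q'=\Lambda c_q\big(V_q-V(\xi)\big).
\end{equation}
Fix the constant in the phase of the idler so that $\Theta_q=0$ on layer $q$.

\smallskip
\emph{Step 3: the ansatz.} We seek $\psi=\sum U_n\ee^{\ii n\cdot\Phi}$, where $n$ runs over integer vectors with $\sum n_j=1$. At each stage the sum is finite. With $\Psi=n\cdot\Phi$, the error in \eqref{semi} has the coefficients
$$E_n=\ii\big(\pd_t+\eps\nabla\Psi\cdot\nabla+\tfrac\eps2\Delta\Psi\big)U_n+\tfrac\eps2\Delta U_n-\big(\dot\Psi+\tfrac\eps2|\nabla\Psi|^2\big)U_n-\mathcal N_n,$$
where $\mathcal N_n$ is the coefficient of the nonlinearity.

Say that $n$ \emph{lies over} $j$ if $\sum n_iK(k_i)=K(k_j)$ for the unperturbed scheme, with $k_0=0$. Let $\mathbf e_j$ be the $j$th unit vector. If $n$ lies over $j$, then $(n-\mathbf e_j)\cdot\Phi=\sum\mu_q\Theta_q$ with integers $\mu_q$. A term of $E_n$ supported in a core can therefore be \emph{moved} to $E_{\mathbf e_j}$ by multiplying it by $\exp(\ii\sum\mu_q\Theta_q)$. This preserves $\cS^\nu_c$.

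We maintain the following \emph{support rule}: $U_n$ and $E_n$ are supported in the tube of $j$ whenever $n_j\ne0$. The tube of an incoming stream is the union of its rays. The tube of a stream born in collision $q$ consists of the rays through a compact subset of $\operatorname{int}B_q$, and starts at distance $\theta L$ before the end of layer $q$, with $\theta<1$. For a member of a convoy and its idler, this subset is the prescribed support. The last idler in case (b) is regarded as born in the preceding collision. At each step we may increase $\theta$ and widen the tubes by $O(HL)$.

Products respect the rule. So do moves. Indeed, let $n\ne\mathbf e_j$ lie over $j$, and look in each tree at the last collision with $\mu_q\ne0$. One finds that $n$ involves a stream born in the sheet. If $j$ is itself born in the sheet, then $n$ involves a stream born no earlier than $j$ in the same tree. The rule implies that only the $U_{\mathbf e_j}$ survive near $t=\pm T$.

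\smallskip
\emph{Step 4: elimination.} Suppose that the amplitudes lying over streams $j\ne0$ are given in $\sqrt\rho\,\cS^0$. We determine the remaining unknowns. If $n$ lies over nothing, then by (G2) the factor $\eps(\dot\Psi+\frac\eps2|\nabla\Psi|^2)$ tends to a nonzero constant. The equation $E_n=0$ thus takes the form $U_n=\eps(\cdots)$.

The terms lying over $0$ are supported in the sheet, and we move them to $\mathbf e_0$. Write $a=U_{\mathbf e_0}$. The nonlinear terms that contain no $U_n$ of the preceding kind add up to $Wa$ with $W$ real. Indeed, $W$ is a real combination of powers of $|a|^2$ times resonant parts of $|\psi_*|^{2i}$, where $\psi_*$ is the sum of the other streams. As in \eqref{wkb}, we impose $\DD\chi=-W$ and a transport equation for $a$. Every term on the right of the latter contains $\eps$ or a $U_n$ of the preceding kind.

Solve these equations by successive substitution, starting from the incoming sheet. Integration along its rays preserves the classes, because $\xi$ changes by only $O(\sigma^{33}L)$ along them. Each round gains $\sigma^{A-C}$. Consequently $a-a^0$ and these $U_n$ lie in $\cS^{A-C}$. A change of the given amplitudes by $\cS^\nu$ changes them by $\cS^{\nu+A-C}$.

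\smallskip
\emph{Step 5: the reduced equations.} Put $U_{\mathbf e_j}=\sqrt\rho\,b_j$ for $j\neq0$, and
$$\cE^\nu=\sqrt\rho\,(\cS^\nu+H^{-1}\cS^\nu_c).$$
Call a term \emph{harmless} if it lies in $\cE^1$ and changes by $\cE^{\nu+1}$ when the amplitudes change by $\sqrt\rho\,\cS^\nu$. The part of the nonlinearity with $n_0=0$ is, apart from the contributions of Step 4,
$$(m+1)|a^0|^{2m}\psi_*+\tfrac12m^2(m+1)|a^0|^{2m-2}|\psi_*|^2\psi_*+\dots+|\psi_*|^{2m}\psi_*.$$
By \eqref{scales} the following are harmless:
\begin{itemize}
\item the contributions of Step 4, and the terms that retain a factor $\eps$;
\item the last term above (gain $\rho^m$) and the dotted ones (gain $1/\Lambda$);
\item the replacement of $|a^0|$ by $\mathfrak a(\xi)$ (gain $\Lambda\sigma^{33}L/\sigma$);
\item the effects of $\Delta\varphi_j$ and $\pd_1\varphi_j-v_j$ for cylindrical phases (gains $\sigma^{20}$ and $\Lambda\sigma^{35}$).
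\end{itemize}
Move all terms that contain the sheet. Up to harmless terms we get
\begin{align}
E_{\mathbf e_j}&=\ii\sqrt\rho\,\Big(\DD_jb_j-\frac{v_j}HX_j(\xi,b)\Big),\label{red1}\\
E_n&=\ii\DD_jU_n-\frac{\pd_1\varphi_j}H\Big(\sum\mu_q\Theta_q'\Big)U_n\qquad(n\ne\mathbf e_j\text{ over }j).\label{red2}
\end{align}
The $U_n$ in \eqref{red2} will be supported away from the sheet. The vector field $X$ is given by
$$\ii v_jX_j=ub_j+\gamma(V)\sum b_\alpha\bar b_\beta b_\delta\,\ee^{\ii(\Phi_\alpha-\Phi_\beta+\Phi_\delta-\Phi_j)},$$
with the sum over all $\mathbf e_\alpha-\mathbf e_\beta+\mathbf e_\delta$ lying over $j$ and not involving the sheet.

By \eqref{theta} and the choice of the $V_q$, the exponentials that are constant on layer $q$ are exactly those of \eqref{model}. The others oscillate with frequency $\gtrsim\Lambda$. The joints have total length $O(\sigma)$, and the $v_j$ have changed by $O(\sigma)$. Hence
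\begin{equation}\label{avg}
X=X^0+\pd_\xi Y,
\end{equation}
where $Y(\xi,b)$ is a polynomial in $b,\bar b$ with coefficients in $\cS^1$, and $\pd_\xi$ acts on the coefficients. They vanish to the left of $I$ and are constant to the right of it.

\smallskip
\emph{Step 6: the linear problem.} Let $\mathsf r\in\cS^\nu_c$ obey the support rule. For each emitted stream let $e_w(y)\in\cS^\nu$ be supported in its tube. We claim that there is $\delta b\in\cS^\nu$ which obeys the rule, vanishes to the left of a core, is independent of $\xi$ to the right of it, and satisfies
\begin{equation}\label{lin}
\pd_\xi\delta b-dX(b^0)\delta b-\mathsf r\in\cS_c^{\nu+1},\qquad\delta b_w|_{\xi=+\infty}-e_w\in\cS^{\nu+1}.
\end{equation}
By \eqref{avg} it suffices to solve the problem with $X^0$ in place of $X$, up to negligible errors, and then to add $dY(b^0)\delta b$.

We proceed from left to right, for each $y$. Where only phases change, the linearized system is nilpotent in the rotating frame, and forward integration loses only $\sigma^{-\eta}$. The same bound holds on layers of bounded length.

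Now let $y\in B_q$, and write a long layer as $-L\le\tau\le0$. In the rotating frame the matrix of the system is $\mathsf A+O(\ee^{g\tau})$, with $\mathsf A$ from Lemma \ref{amp}. On $[-L,-L^{1/3}]$, integrate the unstable part of $\mathsf A$ backwards from zero and the rest forwards. This solution operator has norm $O(L^2)$, so the perturbation is absorbed by a Neumann series. On $[-L^{1/3},0]$ integrate forwards, with a loss $\exp O(L^{1/3})=O(\sigma^{-\eta})$. Derivatives are estimated by differentiating the equations.

To the left of their tubes the two new components are decoupled and have no source. They therefore decay exponentially to the left, and we cut them off with a negligible error after increasing $\theta$. If their seeds and sources vanish at $y$, the construction reduces to forward integration. So it agrees with the one used outside $B_q$.

Finally, at each $y$ at most one stream is emitted. The two real derivatives of the model solution with respect to its seed $\zeta$ solve the homogeneous equation. By Lemma \ref{amp}(iii), a combination of them adjusts $\delta b_w$ to $e_w$. This proves the claim.

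\smallskip
\emph{Step 7: iteration.} Let $\pi_j$ be the projection onto $\{x_1=0\}$ along the rays of stream $j$. We turn a function $\beta_j(y,\xi)$ into an amplitude by forming $\beta_j(\pi_j(t,x),\xi)$. In a core this changes it by two orders, up to the logarithms allowed in $\cS^\nu$. The operator $\DD_j$ then acts as $H^{-1}(\pd_1\varphi_j)\pd_\xi$.

Start with the amplitudes formed from $b^0+Y(b^0)$, and add the parts of order $1$ of the incoming beams. All remaining errors $E_n$ lie in $\cE^1$ and are negligible before the streams meet. Fix a plane $x_1=\mathrm{const}$ beyond which the emitted streams meet no others, and take $T$ so large that they have crossed it. On this plane their amplitudes $b_w$ differ from the prescribed ones by $\cS^1$.

Suppose that the errors lie in $\cE^\nu$ and these differences in $\cS^\nu$, with $\nu\ge1$. We gain one order in three operations.

First let $n\ne\mathbf e_j$ lie over $j$. Split $E_n$ by a cutoff in $\xi$ that equals $1$ on all cores used so far, and move the inner part. On the outer part $V=0$, so the divisor in \eqref{red2} has size $\Lambda/H$, whereas $\DD_j$ costs only $1/H$. Dividing by it removes the outer part modulo $\cE^{\nu+1}$.

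Next remove the $\sqrt\rho\,\cS^\nu$ part of each $E_{\mathbf e_j}$ by integrating forwards along rays. This changes $b$ by $\cS^\nu$. By \eqref{red1}, the new error lies in $\sqrt\rho\,H^{-1}\cS_c^\nu+\cE^{\nu+1}$.

Finally use \eqref{lin} to remove the part supported in the core and to correct the emitted streams on the chosen plane. This is legitimate because $b-b^0\in\cS^1$ in the core.

We obtain a formal solution. An emitted stream agrees with the prescribed one on the plane, and hence beyond it, since the transport equation improves the order of their difference indefinitely. For an outgoing beam that equation expresses $\pd_1b_j$ through $\pd_yb_j$ and small terms, so all labels cost $\sigma^2/H$. In case (b), flatness on $B$ is read off from $b^0$.
\end{proof}

\section{Blow-up as self-replication}

\subsection{Generations}

Fix a large number $N$, and then a small $\kappa>0$. Generation $l$ uses the parameter $\sigma_l=N^{-\kappa l}$ and the corresponding $\eps_l,\rho_l,D_l$. Its units of length, time and $|\psi|^{2m}$ are
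$$N^{-l}/\eps_l,\qquad N^{-2l}/\eps_l,\qquad N^{2l}\eps_l.$$
In these units the unforced equation \eqref{nls} becomes \eqref{semi}. A unit speed of generation $l+1$ equals $N$ in the units of generation $l$. A unit flux becomes a constant $F_*\le N^{1+2/m}$. The cube $Q=[-1,1]^d$ in $y$-space becomes
$$Q'=N^{\kappa A}\big([-N^{-2},N^{-2}]\times[-N^{-1},N^{-1}]^{d-1}\big).$$

A \emph{site} is a point of space-time at which we apply Proposition \ref{site}. We describe the sites of one generation, measuring their coordinates in multiples of $D_l$. Those of the next generation are their images under
$$\cT(t,x)=N^{\kappa(A+24)}(t/N^2,x/N).$$
Put $M=\lfloor c_0N^{d+1}\rfloor$. The constant $c_0>0$ is chosen so that $Q$ contains $8M+1$ disjoint translates of $9Q'$.
\begin{itemize}
\item There are two \emph{splitters} $S^\pm$, at $t=-2$ and near $x=-12e_1\pm e_2$.
\item Two \emph{main lines} end at each of the points $\cT S^\pm$. Their velocities are near $N(e_1+e_2/2)$ and $N(e_1-e_2/2)$. Each of the four lines carries $M$ \emph{boosters}, at distinct times shortly before its end. These lie within $O(1/N)$ of the origin.
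\item Each booster has two \emph{relays} of its own, at $t=-1$ and near $x=-9e_1\pm e_2$.
\end{itemize}

The pumps of a splitter arrive along its two main lines. Each splitter emits one beam to each of the $8M$ relays, using disjoint translates of $9Q'$. A relay uses these two beams as pumps and emits one beam to its booster. A booster uses the beams from its two relays as pumps. The first booster on a main line emits a beam along that line, and the others amplify it. In addition, $S^+$ uses one more box to emit a convoy, whose target velocity is that of the segment from $S^+$ to the origin $(0,0)$.

At each site the ball spanned by the pumps lies in $\{v>0\}$, and the targets lie outside it and have $v>0$. Lemma \ref{tree} therefore applies, with $\beta=O(1)$ at splitters and relays and $\beta=O(N)$ at boosters.

Suppose that the pumps of the splitters are flat with flux $1$ on $Q$. All sheets are orthogonal to $e_1$, so a beam carries a box from one site to the next by a translation. The splitters emit beams that are flat on translates of $7Q'$, and the relays emit beams that are flat on translates of $5Q'$. Their fluxes can be taken independent of $N$. Along a main line use boxes that decrease strictly from $4Q'$ to $2Q'$. Each booster can contribute any positive flux up to $cN^{-2}$, with $c$ independent of $N$. Since $d-2>2/m$, for large $N$ we have
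\begin{equation}\label{surplus}
McN^{-2}\ge N^{1+2/m}\ge F_*.
\end{equation}
Let each booster contribute $F_*/M$. Then the pumps of the next splitters are again flat with flux $1$ on $Q$, in their own units.

In the actual construction we displace $S^+$ in generation $l$ by a spatial vector $\delta_l$ of length at most $\sigma_lD_l$. Its two main lines and their boosters are displaced with it. Each beam is aimed exactly from the centre of its box to its next site, and the target velocity of a convoy is aimed from the centre of its box to the origin. Each site is viewed in the Galilean frame of its sheet. These adjustments change the velocities by $O(\sigma_l)$, as Proposition \ref{site} allows.

\subsection{The supply of sheets}

The sheets of generation $l$ are emitted by $S^+$ in generation
$$s(l)=l-\lceil32\kappa l\rceil.$$
They use the parameters $c,R,\omega$ of its convoy. Each generation serves at most two later ones. Given the profile required at a site, we transport $a^0$ back to the time of emission and apply Lemma \ref{flight}, with $\chi=0$ at that time. The following lemma is proved in the Appendix.

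\begin{lemma}\label{supply}
Suppose that distinct sites have distinct coordinates $x_1$. Then, for large $s$, the sheets assigned to generation $s$ form a convoy. From its emission until $t=0$, a sheet of generation $l$ satisfies the hypotheses of Lemma \ref{flight} and stays within $\sigma_l^3D_l$ of its central ray.
\end{lemma}

\subsection{Separation of the streams}

Every stream, including idlers and used pumps, is continued until $t=0$.

\begin{lemma}\label{apart}
The sites, the trees and the $\delta_l$ can be chosen so that only finitely many schemes occur, all of them generic and regular, and so that the following holds for generations $l\ge l_0$. Two streams have disjoint supports, except during the window $|t|\le T$ of a site in which both take part.
\end{lemma}

\begin{proof}
\emph{The sites.} Fix the times of the sites. The free vectors are the positions of the splitters and relays and the velocities of the main lines. At each site the pumps and targets are a surjective linear function of these vectors. So Corollary \ref{sard} applies at all sites for almost every choice.

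Prolong each beam between sites to a ray ending at $t=0$. Consider also the following \emph{auxiliary lines}: the line $x=\mathrm{const}$ through each site, the axis $x=0$, and the segments from the points $\cT^iS^+$ to the origin. The position of a ray or an auxiliary line at time $t$ is a linear combination of the free vectors, with scalar coefficients. Comparing the coefficients of the relays, of the main velocities and of the splitters shows that a ray has the same coefficients as another ray or an auxiliary line only at a site where both lie by design. At any other time, a meeting is a condition of codimension $d$.

Hence for almost every choice there are no other meetings. We may also assume that distinct sites have distinct $x_1$. Likewise, if $X\ne S^+$ is a site and $X'\ne X$ is a site of the same or a later generation, we may assume that neither $x(X)$ nor $x(X)-x(X')$ is parallel to $x(S^+)$.

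\smallskip
\emph{The trees.} A ray from a given site meets a line not passing through that site only if its velocity lies on a certain line. By Lemma \ref{tree}(iii) we can first choose the trees so that all their remaining rays miss the axis and the lines $x=\mathrm{const}$ through other sites. The rays of generation $l+i$ shrink to the origin as $i\to\infty$. So there is $i_0$ such that rays whose generations differ by at least $i_0$ stay apart, even after small perturbations.

Now perturb the trees one at a time, separately for each residue of $l$ modulo $i_0$, to remove the finitely many remaining meetings with rays and auxiliary lines. These conditions are open, so by Corollary \ref{sard} we can also make the schemes generic. Away from common sites, a ray of generation $i$ is now at distance $\gtrsim D_i$ from all auxiliary lines and from all rays of the same or later generations. This is far more than the sizes of the beams and the effect of the $O(\sigma_i)$ adjustments.

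\smallskip
\emph{Sheets and beams.} In the coordinates of generation $i$, a sheet sent from generation $s$ to a site of generation $l$ has position approximately
$$x(\cT^{l-i}X)+N^{s-i}w\,t,$$
where $w$ is the velocity of the convoy. Since $l-s\to\infty$, such trajectories either leave every bounded set or accumulate only on auxiliary lines. By Lemma \ref{supply}, sheets therefore meet beams, and the idlers of convoys, only at the intended sites.

\smallskip
\emph{Two sheets.} Let them belong to generations $l\le l'$. In the same convoy they have the same central velocity and stay $\gtrsim D_l$ apart. Otherwise their relative velocity is nearly parallel to $x(S^+)$. If the first is not the sheet of $S^+$, the difference of their destinations makes an angle bounded below with this direction. They again stay $\gtrsim D_l$ apart.

Let the first be the sheet of $S^+$. If $l'>2l$, the second exists only near the origin, and only when the first is already near its site. If $s(l')=l$, the two take part in the same site and then separate at unit speed. In all other cases, changing $\delta_l$ translates the first trajectory and leaves the second fixed. Choose the $\delta_l$ independently and uniformly in their balls. The two central rays then come within $2\sigma_l^3D_l$ of each other with probability $O(\sigma_l^2)$. There are $O(l)$ such pairs for each $l$, and $\sum_{l\ge l_0}l\sigma_l^2$ is small for large $l_0$. So some choice avoids all these events.
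\end{proof}

\subsection{Proof of the Main Theorem}

Let $t_0$ be a time just before the windows of the splitters of generation $l_0$. At that time take their four pump beams, flat with flux $1$ on $Q$, and the finitely many sheets with $s(l)<l_0\le l$. Apply Proposition \ref{site} at every site of generation $l\ge l_0$, and Lemma \ref{flight} between sites and after them. By \eqref{surplus} and Lemma \ref{supply}, each site receives the streams it needs. The two descriptions of a stream agree up to negligible terms where they overlap, and we join them by cutoffs in time.

All estimates are uniform in $l$. Indeed, only finitely many schemes occur, and the sheets and emitted beams are prescribed independently of the incoming streams. So each input of a site has passed through at most $M$ sites since it was prescribed.

Let $\psi$ be the sum of all these pieces. Only finitely many are present before any given $t<0$, so $\psi$ is smooth on $[t_0,0)\times\RR^d$. By Lemma \ref{apart}, its error $f$ in \eqref{nls} is the sum of the errors of the pieces. Those of generation $l$ are smooth up to $t=0$, and all their derivatives are $O(\sigma_l^\infty)$ in the units of that generation. Returning to the original units costs a fixed power of $N^l=\sigma_l^{-1/\kappa}$ for each derivative.

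The series for $f$ therefore converges in $C^\infty([t_0,0]\times\RR^d)$, and its $C^s$ norm tends to zero as $l_0\to\infty$. The supports shrink to the origin as $l_0\to\infty$. By Borel's lemma $f$ extends to a function in $C_c^\infty(\RR\times\RR^d)$.

Between the splitters of generations $l$ and $l+1$ we have $|t|=N^{-2l+O(\kappa l)}$. The used pumps of generation $l$ are still present during that time, and they give
$$\|\psi(t)\|_{L^\infty}^{2m}\gtrsim N^{2l}\eps_l\rho_l^m=N^{2l-O(\kappa l)}.$$
For small $\kappa$ this is the required lower bound. \qed

\begin{question}
Can the force be removed? It plants the seeds, and it also cancels errors which the same instabilities would amplify. Both tasks would have to be performed by the initial data.
\end{question}

\appendix
\section{The exponents of a sheet}

We prove Lemma \ref{supply}. Put $\sigma=\sigma_l$ and $j=l-s(l)$, so that $N^{-j}$ is comparable to $\sigma^{32}$. Write $\approx$ for equality up to factors $\sigma^{O(\kappa)}$; the constant may depend on $A$. Then $\sigma_{s(l)}\approx\sigma$. Every inequality below has room for such factors when $\kappa$ is small.

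Work first in the units of generation $l$, in the frame moving with velocity $c$. Both $c$ and $R$ are of size $\sigma^{32}$, as required for a sheet. The flight lasts $\approx DN^{2j}\approx\sigma^{-88}$. Thus $r$ decreases from $\approx\sigma^{-56}$ at emission to $\sigma^{-1}$ at the site. After the site only a time $O(D)$ remains, during which $r$ decreases by $O(\sigma^8)$. The sheet therefore never reaches its focus.

Its angular width is $O(\sigma HL)=O(\sigma^{36}L)$, which gives the bound on $|\nabla\varphi-w|$. Its thickness is at most $\approx\sigma^{-55}H\le\sigma^{-20}$, and its other dimensions are $O(1)$. All of these are less than $\sigma^3D=\sigma^{-21}$.

Now pass to the units of generation $s(l)$. Lengths are multiplied by $\approx\sigma^{32}$ and densities by $\approx\sigma^{-64/m}$. At emission we find the following.
\begin{itemize}
\item The distance to the focal subspace is $\approx\sigma^{-24}$.
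\item The density is at most $\approx\Lambda\rho\,\sigma^{55}\sigma^{-64/m}\le\rho\,\sigma^{11/3}$.
\item Derivatives in the labels $r+Rt$ and $z$ cost $\approx\sigma^{-32}$, and derivatives across the sheet cost $\approx\sigma^{22}/H$. Both are smaller than $\sigma^2/H$, because $H\le\sigma^{35}$. This is where $m\ge3$ is needed.
\end{itemize}
Hence the amplitude lies in $\sqrt\rho\,\cS^1$. The factor $\ee^{\ii\chi}$ does not change this, since $\chi$ vanishes at emission and $\DD\chi=-|a|^{2m}$.

Finally, the central rays of a convoy are parallel to the line from the centre of its box to the origin. They lie within $\approx D\sigma^{32}=\sigma^8$ of that line, and they are $\approx\sigma^8$ apart in $x_1-v(c)t$. Their thickness is at most $\approx\sigma^{12}$. So the sheets form a convoy. \qed

\end{document}
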